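\documentclass{amsart}
\usepackage{amssymb}
\title{Finite Chevalley groups, loop groups and the centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Loop}{\mathcal{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\begin{abstract}
Let $G$ be a connected compact Lie group, $\ell$ a prime and $q$ a power of another prime. Let $e$ be the exponent of the $\ell$-primary part of the component group of the centre of $G$, and put $m=\max(\ell,e)$. We prove that $BG(\F_q)$ and the classifying space of the loop group $\Loop G$ have isomorphic mod $\ell$ cohomology if $q\equiv1\bmod \ell m$, and isomorphic cohomology algebras over the Steenrod algebra if $q\equiv1\bmod\ell^4m$. The first isomorphism comes from an isomorphism of Leray--Serre spectral sequences, for which the modulus $\ell m$ is best possible for every value of $e$.
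\end{abstract}

\maketitle

\section{Introduction}

Fix distinct primes $p$ and $\ell$, a power $q$ of $p$, and a connected compact Lie group $G$. We write $G(\F_q)$ and $\G=G(\overline{\F}_p)$ for the groups of points of the split reductive group scheme with the root datum of $G$. Thus $G(\F_q)=\G^F$, where $F$ is the $q$-th power Frobenius map. Chains and cohomology have coefficients in $k=\F_\ell$ unless others are shown. Let $X$ be the Bousfield--Kan $\ell$-completion of $B\G$. The free and the twisted loop space
\[
\Loop X=\{\lambda\in X^I\mid\lambda(1)=\lambda(0)\},\qquad
\Loop_FX=\{\lambda\in X^I\mid\lambda(1)=F\lambda(0)\}
\]
are fibred over $X$ by evaluation at $0$, with fibre $\Omega X$. They are related to $G(\F_q)$ and to $\Loop BG\simeq B\Loop G$ by \cite[Theorem 12.2]{F} and \cite[Theorem 1.4]{FM}.

\begin{theorem}[Friedlander, Friedlander--Mislin]\label{fm}
There is an equivalence $X\simeq BG^\wedge_\ell$, compatible with the inclusions of maximal tori. The natural maps $B\G\to X$ and $BG(\F_q)\to\Loop_FX$ are mod $\ell$ homology equivalences.
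\end{theorem}

Quillen's computation \cite{Q2} for $GL_n(\F_q)$ shows that its cohomology agrees with that of $\Loop BU(n)$ under a congruence on $q$. Tezuka \cite{Te} proposed that this is a general phenomenon.

\begin{conjecture}\label{tez}
If $q\equiv1\bmod\ell$, and $q\equiv1\bmod4$ when $\ell=2$, then the rings $H^*(BG(\F_q))$ and $H^*(\Loop BG)$ are isomorphic.
\end{conjecture}

Kameko \cite{K} found an integer $b$ such that the Leray--Serre spectral sequences of $\Loop_FX$ and $\Loop X$ over $X$ are isomorphic for all $q=p^{ab}$, $a\ge1$. The two cohomologies are then isomorphic as graded vector spaces. His $b$ is a multiple of $\ell^{2(\dim G)^2}$. For semisimple $G$, Grodal and Lahtinen \cite{GL} showed that such an isomorphism follows from the existence of a \emph{fundamental class}, that is, a class in $H^{\dim G}(\Loop_FX)$ which is non-zero on the fibre. They obtained one when $q-1$ is divisible by a power of $\ell$ depending on $G$. Under Tezuka's congruence they obtained one for simply connected $G$, except in the presence of a factor $E_6,E_7,E_8$ for $\ell\le3$, $F_4$ for $\ell=3$, or $E_8$ for $\ell=5$. They asked whether it always exists.

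We show that the congruence can be made to depend on the centre alone. Let $e=e(G)$ be the exponent of the Sylow $\ell$-subgroup of $\pi_0Z(G)$, and put
\[
m=\max(\ell,e).
\]

\begin{theorem}\label{main}
If $q\equiv1\bmod\ell m$, then a fundamental class exists, the Leray--Serre spectral sequences of $\Loop_FX$ and $\Loop X$ over $X$ are isomorphic, and
\[
H^*(BG(\F_q))\cong H^*(\Loop BG)
\]
as graded $H^*(BG)$-modules.
\end{theorem}

For example, $q\equiv1\bmod\ell^2$ suffices for all groups with connected centre and for all exceptional groups. For $\ell=2$ this is Tezuka's congruence. A slightly stronger congruence gives the conclusion of Conjecture~\ref{tez}.

\begin{theorem}\label{ring}
If $q\equiv1\bmod\ell^4m$, then $H^*(BG(\F_q))$ and $H^*(\Loop BG)$ are isomorphic as algebras over the Steenrod algebra.
\end{theorem}

The circle shows that one has to assume $q\equiv1\bmod\ell$. The rest of the hypothesis of Theorem~\ref{main} is also needed.

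\begin{theorem}\label{sharp}
Let $e\ge1$ be a power of $\ell$, let $m=\max(\ell,e)$, and let $q\equiv1\bmod\ell$.
\begin{enumerate}
\item If $q\not\equiv1\bmod\ell m$, there is a group $G$ with $e(G)=e$ for which no fundamental class exists and the two spectral sequences are not isomorphic.
\item If $q\not\equiv1\bmod e$, then $G=SU(\ell e)/\mu_\ell$ has $e(G)=e$, and $H^*(BG(\F_q))$ and $H^*(\Loop BG)$ are not isomorphic as graded vector spaces.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{sharp} concerns the worst group with a given $e$. For particular groups, such as $SU(n)$, a weaker congruence suffices. For an abstract isomorphism of graded vector spaces our results leave two candidates, $m$ and $\ell m$, for the best modulus. For an isomorphism of rings they place it between $m$ and $\ell^4m$. We do not determine these two moduli exactly.
\end{remark}

We construct the fundamental class over the normalizer of a maximal torus. There the obstruction to its existence lies in the cohomology of a group of units, and is additive in the twisting. This allows us to split it into pieces which come from permutation lattices or from lattices of small rank.

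Several ideas are borrowed. Lemma~\ref{section} is a form of the criterion of \cite{GL}. The use of power maps on the equivariant chains of a torus goes back to Lieberman (see \cite{Sa}), and related obstruction classes occur in \cite{CV,To,P}. The induction in Lemma~\ref{glue} is modelled on \cite{AGMV}, and its analysis of commuting pairs on \cite{BFM}.

Section~\ref{sec2} gives the integer $b$ and two lemmas on lattices. Section~\ref{sec3} reduces Theorem~\ref{main} to Lemma~\ref{key}, which is proved in Section~\ref{sec4}. Theorems~\ref{ring} and~\ref{sharp} are proved in Sections~\ref{sec5} and~\ref{sec6}.

\section{The integer $b$}\label{sec2}

We take $b$ to be the order of $p$ in $(\Z/\ell m)^\times$, so that Theorem~\ref{main} applies precisely to the powers $q=p^{ab}$. The two lemmas of this section are the source of this modulus.

A \emph{lattice} is a finitely generated free $\Z_\ell$-module $M$ with an action of a finite group $\Pi$. Let $BM$ be its simplicial classifying group and let $I$ be the augmentation ideal of the simplicial ring $k[BM]$. Then
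\begin{equation}\label{trunc}
k[BM]\longrightarrow k[BM]/I^j\quad\text{is a weak equivalence for }j>\operatorname{rank}M.
\end{equation}
Indeed, for $M=\Z$ the map $I\to I/I^2$ is an equivalence, and for $j\ge2$ the quotient $I^j/I^{j+1}$ has homology $\bigwedge^j(k)=0$. The case of $\Z^r$ follows by taking tensor products. Passing to $\Z_\ell^r$ changes neither the homology nor the quotients by $I^j$.

Let $U(M)=\varprojlim_j(1+I/I^j)$, a simplicial $\Z_\ell$-module under multiplication. Viewing the elements of $BM$ as units gives a natural map
\[
\eta_M:M[1]\simeq BM\longrightarrow U(M)
\]
in the derived category of $\Z_\ell\Pi$-modules. By \eqref{trunc}, the pointed space $U(M)$ is naturally equivalent to $I$. Taking $\pi_2$ of homotopy fixed points, we get a natural isomorphism
\begin{equation}\label{add}
H^{-2}(\Pi;U(M))\cong H^{-2}(\Pi;\widetilde C_*(BM)).
\end{equation}
In particular this group is killed by $\ell$.

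Let $K$ be a group mapping to $\Pi$. We call $c\in H^2(K;M)$ \emph{negligible} if its image in $H^1(K;U(M))$ is zero. Negligible classes form a $\Z_\ell$-submodule, and are preserved by pullback and by maps of lattices.

\begin{lemma}\label{rank}
Suppose that $M$ is a direct sum of submodules $M_i$ of rank less than $\ell^j$ which are permuted by $\Pi$. Then $\ell^j\eta_M=0$. Hence $\ell^jc$ is negligible for all $c\in H^2(K;M)$.
\end{lemma}

\begin{proof}
The map $\eta_M$ factors through $\bigoplus_iU(M_i)$. By \eqref{trunc} this is equivariantly equivalent to the sum of the groups $1+I/I^{\ell^j}$, which are killed by $\ell^j$.
\end{proof}

Next let $L$ be a lattice and let $\Lambda\subset L^\Pi$ be a saturated sublattice. Let $\Omega_1,\dots,\Omega_s$ be non-empty finite $\Pi$-sets, let $M_i=\Z_\ell[\Omega_i]$, and let $u_i\in M_i$ be the sum of the basis vectors. Suppose given equivariant maps $g_i:M_i\to L$ with $z_i=g_i(u_i)\in\Lambda$. Define $J$ by the exact sequence
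\[
0\to\Z_\ell^s\xrightarrow{(u_i-z_i)}\Lambda\oplus\bigoplus_iM_i\to J\to0 .
\]
It is an extension of $\bigoplus_iM_i/\Z_\ell u_i$ by $\Lambda$, and the $g_i$ induce $g:J\to L$. For $\iota\in H^2(K;J)$, let $\delta_i\iota\in H^3(K;\Z_\ell)$ be the $i$-th component of the coboundary. It is also the coboundary of the image of $\iota$ in $H^2(K;M_i/\Z_\ell u_i)$.

\begin{lemma}\label{perm}
Suppose that for each $i$ either $\delta_i\iota$ is divisible by $\ell$, or $g_i$ is constant modulo $\ell L$ on $\Omega_i$. Then $\ell g_*\iota$ is negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{rank} we can choose null-homotopies $h_M$ of $\ell\eta_M$ for $M=M_i,\Lambda,\Z_\ell$, the last two inflated from the trivial group. For $u\in M^\Pi$, viewed as a map $\Z_\ell\to M$, the null-homotopies $h_Mu$ and $U(u)h_{\Z_\ell}$ differ by a class $d(u)\in H^{-2}(\Pi;U(M))$. The $h_M$ make $\ell\eta_Lg$ null on $\Lambda\oplus\bigoplus M_i$. So it factors through $J[1]\to\Z_\ell^s[2]$, and up to sign
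\[
\eta_{L*}(\ell g_*\iota)=\sum_i d_i\cdot\delta_i\iota,\qquad d_i=g_{i*}d(u_i)-d(z_i)\in H^{-2}(\Pi;U(L)).
\]
By \eqref{add}, the $i$-th term vanishes if $\ell$ divides $\delta_i\iota$. If $\ell\nmid|\Omega_i|$, then $u_i$ spans a direct summand and $\delta_i\iota=0$. So assume that $\ell$ divides $|\Omega_i|$ and that $g_i$ is constant modulo $\ell$. We show that $d_i=0$.

In this case $z_i=\ell z$ with $z\in\Lambda$. As $\pi_2U(\Z_\ell)=0$, we have $d(z_i)=\ell d(z)=0$. For the other term we use \eqref{add} and the equivariant decomposition
\[
\widetilde C_*(BM_i)\simeq\bigoplus_{\emptyset\ne\Omega'\subset\Omega_i}\widetilde C_*(B\Z_\ell)^{\otimes\Omega'} .
\]
The summand for $\Omega'$ has homology only in degree $j=|\Omega'|$, so those with $j=1$ do not contribute to $H^{-2}$. Let $j\ge2$ and let $L'$ be the saturation of the span of $g_i(\Omega')$. On this summand $g_{i*}$ factors through $\widetilde C_*(BL')$, which has no homology above degree $j$. The resulting map, in the derived category of the stabilizer of $\Omega'$, is therefore determined by its effect on $H_j$. That effect is zero, because $g_i$ has rank at most one modulo $\ell$. By Frobenius reciprocity $g_{i*}d(u_i)=0$.
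\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec3}

For a fibration $Y\to B$, let $C(Y)$ be the local system of chain complexes on $B$ formed by the chains of the fibres, and let $\epsilon:C(Y)\to k$ be the augmentation. Maps of local systems are taken in the derived sense. A \emph{homological section} is a class $s\in H^0(B;C(Y))$, that is, a map $k\to C(Y)$, with $\epsilon s=1$.

Suppose that the fibres are connected and satisfy mod $\ell$ Poincar\'e duality in dimension $d$, with trivial monodromy in degree $d$. Fibrewise duality then identifies homological sections with classes in $H^d(Y)$ whose integral over the fibre is $1$. In particular, $\Loop_FX\to X$ has a homological section if and only if it has a fundamental class.

\begin{lemma}\label{section}
The spectral sequences of $\Loop_FX$ and $\Loop X$ over $X$ are isomorphic if and only if $\Loop_FX\to X$ has a homological section. In that case $H^*(\Loop_FX)\cong H^*(\Loop X)$ as $H^*(X)$-modules.
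\end{lemma}

\begin{proof}
Given a homological section $s$, concatenation of paths defines
\begin{equation}\label{phi}
\Phi:C(\Loop X)\xrightarrow{1\otimes s}C(\Loop X)\otimes C(\Loop_FX)\longrightarrow C(\Loop_FX).
\end{equation}
On a fibre, $\Phi$ is multiplication by the class of a point, so it is an equivalence. The spectral sequence from $E_2$ on and the $H^*(X)$-module depend only on the local system.

Conversely, constant loops give a section of $\Loop X$, so $E_\infty^{0,\dim G}\ne0$ for $\Loop X$. If the spectral sequences are isomorphic, the same holds for $\Loop_FX$.
\end{proof}

Put $\E=C(\Loop_FX)$ and $h(K)=H^0(BK;\E)$ for $K\subset\G$. Since $X$ is simply connected, Theorem~\ref{fm} gives $h(\G)=H^0(X;\E)$. Let $T\subset\G$ be the split maximal torus, $N$ its normalizer and $W=N/T$.

\begin{lemma}\label{transfer}
Let $K\subset\G$ be a closed subgroup with $K^0$ reductive, and let $S$ be a maximal torus of $K$. Then $h(K)\to h(N_K(S))$ is injective. If $\E$ has a homological section over $BN$, then it has one over $X$.
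\end{lemma}

\begin{proof}
For all sufficiently divisible powers $q'=p^j$, the index of $N_K(S)(\F_{q'})$ in $K(\F_{q'})$ is
\[
q'^{\,n}\,|W'|^{-1}\sum_{w\in W'}q'^{\,l(w)},
\]
where $W'$ is the Weyl group of $K^0$ and $n$ is the number of its positive roots. This is prime to $\ell$ once $q'$ is $\ell$-adically close to $1$. The groups $h(K(\F_{q'}))$ are finite, so their inverse limit is $h(K)$, and likewise for $N_K(S)$. The transfer gives the first assertion. It also gives a homological section over each $B\G(\F_{q'})$ of the sequence. An inverse limit of non-empty finite sets is non-empty, and the second assertion follows.
\end{proof}

Let $S$ be a torus over $\overline\F_p$ and let $\widetilde S$ be the inverse limit of $S$ under the $\ell$-th power map. The kernel $L_S$ of $\widetilde S\to S$ is isomorphic to the cocharacter lattice tensored with $\Z_\ell$. Let a group $K$ act on $S$ through a finite quotient. A \emph{$K$-torsor} is a set $A$ with compatible actions of $K$ and $S$, the latter simply transitive. It has a class in $H^1(K;S)$, whose coboundary we denote by $[A]\in H^2(K;L_S)$.

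The homotopy orbit space $\widehat A=A_{h\widetilde S}$ is functorial in $(K,S,A)$. The fibration $\widehat A_{hK}\to BK$ is the principal $BL_S$-fibration with class $[A]$. We write $C(A)$ for its local system, and speak of homological sections of $A$.

\begin{lemma}\label{negl}
The torsor $A$ has a homological section if and only if $[A]$ is negligible.
\end{lemma}

\begin{proof}
The image of $[A]$ in $H^1(K;U(L_S))$ classifies the principal fibration with fibre $\widehat A\times^{BL_S}U(L_S)$. This fibre consists of the elements of augmentation $1$ in the $I$-adic completion of $k[\widehat A]$. By \eqref{trunc}, homotopy classes of its sections are homological sections of $A$.
\end{proof}

Suppose now that $S\subset\G$ is a split torus, normal in $K\subset\G$, and that $xF(x)^{-1}\in S$ for all $x\in K$. Let $S_F$ be the $K$-torsor $S$ with the action $x\cdot y=xyF(x)^{-1}$. The same action on $\G$ has homotopy orbit space $\Loop_FB\G$. So there is a map $(S_F)_{hK}\to\Loop_FX$ over $BK\to X$.

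The map $(S_F)_{hK}\to(\widehat{S_F})_{hK}$ is a mod $\ell$ homology equivalence. Indeed, on fibres over $B(K/S)$ it is $BS^F\to B(\widetilde S\times S^F_\ell)$, where $S^F_\ell$ is the Sylow $\ell$-subgroup of $S^F$, and $\widetilde S$ is uniquely $\ell$-divisible. The spaces $X$ and $\Loop_FX$ are local for mod $\ell$ homology. Hence our map extends over $(\widehat{S_F})_{hK}$, uniquely up to contractible choice, and we obtain
\begin{equation}\label{incl}
C(S_F)\longrightarrow\E|_{BK}.
\end{equation}
This map preserves augmentations. It is natural for inclusions of pairs $(K,S)$ and for conjugation by $\G^F$. For $K=S$, the same uniqueness identifies $\widehat{S_F}$ with the fibre of $\Loop_F(BS^\wedge_\ell)\to BS^\wedge_\ell$, and \eqref{incl} with the map induced by $BS^\wedge_\ell\to X$.

The construction applies to $(N,T)$, since $F$ acts trivially on $W$. Put $L=L_T$. The following lemma is proved in the next section.

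\begin{lemma}\label{key}
If $q\equiv1\bmod\ell m$, then $[T_F]\in H^2(N;L)$ is negligible.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{key} and~\ref{negl}, $T_F$ has a homological section over $BN$. Its image under \eqref{incl} is a homological section of $\E$ over $BN$. Now apply Lemmas~\ref{transfer} and~\ref{section} and Theorem~\ref{fm}.
\end{proof}

\section{Proof of Lemma~\ref{key}}\label{sec4}

By the transfer it suffices to work over the preimage $N_\Pi$ of a Sylow $\ell$-subgroup $\Pi\subset W$. For a lattice $M$ put $T_M=M\otimes\Q/\Z$. Thus $T_L$ is the $\ell$-primary part of $T$. We replace every cocycle with values in a torus by its $\ell$-primary component. The Tits group, generated by the standard representatives of the reflections, is fixed by $F$, maps onto $W$, and meets $T$ in elements of order at most $2$. So the cocycle $c(x)=xF(x)^{-1}$ is multiplication by $1-q$ on $T_L$ and vanishes on the Tits group.

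We say that an equivariant map $f:L\to M$ \emph{extends} if there is a cocycle $\iota_f:N_\Pi\to T_M$ which induces $f$ on $T$ and whose values on the Tits group are killed by $\ell$. For odd $\ell$ every $f$ extends, by the cocycle which is zero on the Tits group.

We shall write $m\cdot\mathrm{id}_L$ as a sum of composites
\[
L\xrightarrow{f}M\xrightarrow{g}L
\]
such that $f$ extends and $\ell g_*[\iota_f]$ is negligible. This will prove the lemma. For $(1-q)/m$ is divisible by $\ell$, so $c=\frac{1-q}{m}\sum g\iota_f$, as one sees on $T$ and on the Tits group.

Write $L\otimes\Q=V_0\oplus\bigoplus_iV_i$, where $V_0$ is central and the $V_i$ belong to the simple factors. Write $x=x_0+\sum x_i$ accordingly, and put $\Lambda=L\cap V_0$. Let $Q_i\subset P_i\subset V_i$ be the coroot and coweight lattices over $\Z_\ell$. The cokernel of $L\to\bigoplus P_i$ is dual to the Sylow $\ell$-subgroup of $\pi_0Z(G)$. Hence
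\begin{equation}\label{centre}
mP_i\subset L+V_0 .
\end{equation}
In simply laced types we identify weights with coweights by the form for which roots have square length $2$.

We construct cocycles as follows. Let $N'$ be the preimage of $N_\Pi$ in the product of $Z(\G)^0$ and the simply connected simple factors. Let $\Omega$ be a $\Pi$-stable set of roots, or of weights of a minuscule representation. Then $N'$ acts on the corresponding basis vectors by monomial matrices, and the Tits group acts by signed permutations. The diagonal parts form a cocycle $N'\to T_{\Z_\ell[\Omega]}$ which induces $x\mapsto\sum_\omega\omega(x)[\omega]$ on the torus. A cocycle on $N'$ descends to $N_\Pi$ when the map of lattices that it induces extends to $L$, since it then vanishes on the kernel of $N'\to N_\Pi$.

\subsection*{Factors not of type $A$, for odd $\ell$}
We factor $x\mapsto mx_i$. In types $B$, $C$, $D$ the lattice $P_i=Q_i$ has a basis permuted up to sign. In the exceptional types, other than $E_6$ with $\ell=3$, the lattice $P_i=Q_i$ has rank less than $\ell^2$. In both cases take $M=Q_i$, $f(x)=x_i$ and $g=m$, and apply Lemma~\ref{rank}.

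The root system $E_6$ has $40$ subsystems of type $A_2^3$, so for $\ell=3$ one of them is $\Pi$-stable. Let $M$ be its coroot lattice. Then $3P_i\subset M$. Take $f(x)=mx_i$, let $g$ be the inclusion, and apply Lemma~\ref{rank} to the three summands of rank two.

\subsection*{Factors not of type $A$, for $\ell=2$}
Let $n$ be the rank of the factor. There is a $\Pi$-stable set of roots $\pm\beta_1,\dots,\pm\beta_j$ with the $\beta_t$ mutually orthogonal, where $j=n-1$ for $D_n$ with $n$ odd, $j=4$ for $E_6$, and $j=n$ otherwise. For $B_n$ and $C_n$ take the roots on the coordinate axes. In the other cases the number of such sets is odd. For $D_n$ it is the number of maximal matchings of $n$ points. For $G_2$, $F_4$ (long roots), $E_6$, $E_7$, $E_8$ it is $3$, $3$, $135$, $135$, $2025$.

Put $M=\bigoplus_t\Z_2\beta_t^\vee$ and $f(x)=\sum_t\beta_t(x)\beta_t^\vee$, and let $g$ be $m/2$ times the inclusion. Then $gf$ is $m$ times the projection onto the span of the $\beta_t^\vee$. The map $f$ extends, by the cocycle of the set $\{\pm\beta_t\}$: its entries at $\beta_t$ and $-\beta_t$ are mutually inverse, so it takes values in $T_M$. Lemma~\ref{rank} applies.

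For $E_6$ a plane in $V_i$ remains. It contains three weights of the $27$-dimensional representation. They have square length $4/3$ and sum zero, and form a $\Pi$-stable set $\Omega$. Put $M=\Z_2[\Omega]$, $f(x)=\sum\omega(x)[\omega]$ and $g[\omega]=\frac m2\omega$. These maps are integral because $P_i=Q_i$ over $\Z_2$. The composite $gf$ is $m$ times the projection onto the plane, $f$ extends, and Lemma~\ref{rank} applies again.

For $D_n$ with $n$ odd a line remains. It is included in the last step.

\subsection*{The centre and the remaining factors}
For a factor of type $A$, let $\Omega_i$ be the set of weights of the standard representation, and put $\lambda_i=m$. For $\ell=2$ and a factor $D_n$ with $n\ge5$ odd, let $\Omega_i=\{\pm\varepsilon\}$ be the two weights of the vector representation which are orthogonal to the $\beta_t$, and put $\lambda_i=m/2$. In the second case $\varepsilon\in2P_i+Q_i$ and $2\varepsilon\in Q_i$. So in both cases \eqref{centre} gives $v_i\in V_0$ such that
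\[
g_i[\omega]=\lambda_i\omega+v_i\in L\qquad\text{for all }\omega\in\Omega_i .
\]
As $g_i(u_i)=|\Omega_i|v_i\in\Lambda$, we may form $g:J\to L$ as in Section~\ref{sec2}. Define
\[
f:L\to J\otimes\Q,\qquad f(x)=mx_0+\sum_i\sum_{\omega\in\Omega_i}\omega(x)[\omega].
\]
Then $gf$ is $m$ times the projection onto the sum of $V_0$ and the spans of the $\Omega_i$. This is exactly the part of $m\cdot\mathrm{id}_L$ not yet accounted for. In particular $gf(L)\subset L$.

For $x\in L$ and fixed $i$, the numbers $\omega(x)$ are congruent modulo $\Z_\ell$. So $f(x)$ differs from an element of $J$ by some $y\in V_0$, and applying $g$ shows that $y\in\Lambda$. Thus $f(L)\subset J$. The map $f$ extends: add the cocycles of the $\Omega_i$ to the $m$-th power of the projection $N'\to Z(\G)^0$.

It remains to check the hypothesis of Lemma~\ref{perm} for $\iota=[\iota_f]$. In type $A$ we have $g_i[\omega]-g_i[\omega']\in mQ_i\subset\ell L$. In type $D$, the class $\delta_i\iota$ is obtained, up to sign, from the central extension $N'\to N_\Pi$ by applying the central character of the vector representation and then the coboundary. Since $n$ is odd, this character is the square of the central character of a half-spin representation. So $\delta_i\iota$ is divisible by $2$. This proves Lemma~\ref{key}. \qed

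\section{Proof of Theorem~\ref{ring}}\label{sec5}

The map \eqref{phi} will be multiplicative if $s$ commutes with the diagonal. The transfer does not preserve this property. We therefore construct a canonical section over $BN$ and show that it extends to $B\G$.

\begin{lemma}\label{factor}
Let $T\subset K\subset N$, and suppose that $T_F$ has a homological section over $BK$. Let $\rho:A\to A'$ be a map of $K$-torsors which is equivariant for the $j$-th power map of $T$, where $j\in\Z\cap(q-1)\Z_\ell$. Then $\rho_*=s\epsilon$ for a homological section $s$ of $A'$.
\end{lemma}

\begin{proof}
Let $K'=T\rtimes K$, and let $A_j$ be $T$ with the action $(t,x)\cdot y=t^jxyx^{-1}$. The pullbacks of $[T_F]$ along the multiplication and the projection $K'\to K$ differ by $(1-q)[A_1]$. Hence $[A_j]=j[A_1]$ is negligible, and $A_j$ has a homological section $s$.

The total space of $\widehat A_1$ over $BK'$ is $B(\widetilde T\rtimes K)$, and $\widetilde T$ is uniquely $\ell$-divisible. So maps $C(A_1)\to C(A_j)$ correspond to elements of the Pontryagin ring $R=H^0(K;C_*(BL))$. The power map corresponds to $1$, and $s\epsilon$ corresponds to $s|_K$. The augmentation ideal of $R$ is nilpotent, so $s|_K$ is a unit. Multiplying $s$ by the inflation of its inverse, we arrange that $s\epsilon$ is the power map. Finally, a cocycle for $A$ defines a homomorphism $K\to K'$ along which $A_1\to A_j$ pulls back to $\rho$.
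\end{proof}

A \emph{basic triple} $(M,T',T'')$ consists of a connected reductive subgroup $M\subset\G$ of maximal rank with adjoint group $(PGL_\ell)^j$, and the preimages $T'$, $T''$ of the diagonal torus and of the torus of circulant matrices under some such identification.

\begin{lemma}\label{glue}
Suppose given classes $s_{T'}\in h(N_\G(T'))$ for all maximal tori $T'$, compatible with conjugation. Suppose that $s_{T'}=s_{T''}$ on the common normalizer of $M$, $T'$ and $T''$, for each basic triple. Then $s_T$ extends to a class in $h(\G)$.
\end{lemma}

\begin{proof}
Let $K$ be a closed subgroup with $K^0$ reductive of maximal rank. We construct $s_K\in h(K)$ which agrees with $s_{T'}$ on $N_K(T')$ for one, and hence every, maximal torus $T'\subset K$. By Lemma~\ref{transfer} such a class is unique, and so it is compatible with conjugation. We use induction on $\dim K$. There is nothing to prove if $K^0$ is a torus.

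Let $H=K^0/Z(K^0)\ne1$. For $z\in H$ of order $\ell$, let $K_z$ be its stabilizer in $K$ and let $\tilde z\in K^0$ be a lift. Then $K_z^0=C_{K^0}(\tilde z)^0$ is reductive of maximal rank and of smaller dimension. So $s_z=s_{K_z}$ is defined.

\emph{Step 1. If $z$ and $z'$ commute, then $s_z=s_{z'}$ on $C=K_z\cap K_{z'}$.} The group $C^0$ is reductive. Let $S$ be a maximal torus in it. Put $M=C_{K^0}(S)$, which contains $\tilde z$ and $\tilde z'$, and put
\[
T'=C_M(\tilde z)^0,\qquad T''=C_M(\tilde z')^0 .
\]
The fixed group of $\tilde z'$ on $T'$ has identity component $S$, which is central. An automorphism of a non-trivial connected semisimple group has infinitely many fixed points \cite[\S10]{St}. So $T'$ is a torus, and is maximal in $M$.

The element $w$ of the Weyl group of $M$ defined by $\tilde z'$ has $w^\ell=1$, and is non-trivial on each simple factor. The Coxeter number of each factor is therefore at least $\ell$. It is at most $\ell$, because $z$ is regular of order $\ell$ in the adjoint group of the factor. A prime Coxeter number occurs only in type $A$. Thus each factor has type $A_{\ell-1}$ and $w$ is an $\ell$-cycle in it. So $(M,T',T'')$ is a basic triple. The group $N_C(S)$ normalizes $M$, $T'$ and $T''$, and on it $s_z=s_{T'}=s_{T''}=s_{z'}$. Step 1 follows from Lemma~\ref{transfer}.

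Fix a maximal torus $T'\subset K$. Let $\Gamma=K(\F_{q'})$, with $q'$ as in the proof of Lemma~\ref{transfer}, and let $\Gamma_0=K^0(\F_{q'})$. Let $\overline\Gamma_0$ be the image of $\Gamma_0$ in $H$, and let $Z_0$ be the Sylow $\ell$-subgroup of the kernel.

\emph{Step 2. Let $P\supset Z_0$ be an $\ell$-subgroup of $\Gamma$. Then $s_z|_P$ is the same for all $z\in\overline\Gamma_0^P$ of order $\ell$.} The group $R=\{x\in\Gamma_0\mid[x,P]\subset Z_0\}$ normalizes $P$. It maps onto $\overline\Gamma_0^P$, by coprime action. An $\ell'$-element of $R$ centralizes $Z_0$ and $P/Z_0$, and hence $P$. It then acts trivially on $H^*(P;H_*\E)$, and so on $h(P)$. Thus $R$ acts on $h(P)$ through an $\ell$-group.

Let $R_1$ be a Sylow $\ell$-subgroup of $R$, and let $y$ be a central element of order $\ell$ in its image in $\overline\Gamma_0^P$. The class $s_y|_P$ is fixed by $R_1\subset K_y$, hence by $R$. Every $z$ commutes with an $R$-conjugate of $y$. By Step 1, $s_z|_P=s_y|_P$.

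\emph{Step 3.} Choose a Sylow $\ell$-subgroup $\Sigma$ of $\Gamma$ inside $N_\Gamma(T')$. For large $q'$ it fixes an element $z$ of order $\ell$ in the image of $T'(\F_{q'})$, and then $s_{T'}=s_z$ on $\Sigma$. By Step 2, applied to the groups $\Sigma\cap x\Sigma x^{-1}$, this class is stable in the sense of Cartan and Eilenberg. So it extends uniquely to $\Gamma$. The extension agrees with $s_{T'}$ on $N_\Gamma(T')$, since it does so on $\Sigma$. The limit over $q'$ is $s_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ring}]
By \cite[Theorem A]{BMO}, the $\ell$-fusion system of $G(\F_q)$ depends only on $G$ and the closed subgroup of $\Z_\ell^\times$ generated by $q$. The same is then true of its cohomology as an algebra over the Steenrod algebra. After changing $p$, we may thus assume that $p-1$ has $\ell$-adic valuation $2$ and that $q=p^{\ell^3n}$, where $n$ is a power of $\ell$ divisible by $m/\ell$. Let $\phi$ be the $p$-th power Frobenius map.

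Choose a complement to $Z(\G)^0$ in $Z(\G)$, and let $Z_1$ be the group of $\ell$-th powers in its Sylow $\ell$-subgroup. The exponent of $Z_1$ divides $n$, and the Chevalley group $\G/Z_1$ has $e\le\ell$. We denote images in $\G/Z_1$ by a bar. By Lemma~\ref{key}, $\overline T_\phi$ has a homological section $\sigma_0$. There are $N$-equivariant power maps
\[
\overline T_\phi\longrightarrow\overline T_{\phi^\ell}\xrightarrow{\ \rho\ }T_F
\]
with exponents $(p^\ell-1)/(p-1)$ and $(q-1)/(p^\ell-1)$. The second exponent is divisible by $\ell^2n$, so $\rho$ factors through the $\ell^2$-th power map of $\overline T$. Lemma~\ref{factor}, applied to $\G/Z_1$ and $\phi$, gives $\rho_*=s\epsilon$. Consequently:
\begin{itemize}
\item[$(*)$] for every $K\subset N$ and every homological section $\sigma$ of $\overline T_{\phi^\ell}$ over $BK$, we have $\rho_*\sigma=s|_K$.
\end{itemize}
Let $s_T\in h(N)$ be the image of $s$ under \eqref{incl}, and define $s_{T'}$ for the other maximal tori by conjugation. Tori which are split over $\F_p$ are conjugate under $\G^\phi$. So $(*)$ describes $s_{T'}$ for each of them.

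We check the hypothesis of Lemma~\ref{glue}. After conjugation we may assume that the triple is $(M,T,T')$ and that the identification of the adjoint group of $M$ is defined over $\F_p$. Then $T'$ is split over $\F_p$, since $\ell$ divides $p-1$. Let $K$ be the common normalizer, and put $S=Z(M)^0$. For $x\in K$ we have
\[
x\phi(x)^{-1}\in T\cap T'=Z(M).
\]
Let $w$ be the product of the $\ell$-cycles, and let $\pi=1+w+\dots+w^{\ell-1}:T\to S$. On lattices, $\pi$ is $\ell$ times the projection along the coroots of $M$, so it commutes with $K$. On $Z(M)$ it is the $\ell$-th power map. With $u=(p^\ell-1)/(\ell(p-1))$ we therefore get
\[
x\phi^\ell(x)^{-1}=(x\phi(x)^{-1})^{u\ell}=\pi(x\phi(x)^{-1})^u\in S .
\]
Hence the $K$-torsors $\overline S_{\phi^\ell}$ and $S_F$ are defined, and $\pi^u:\overline T_\phi\to\overline S_{\phi^\ell}$ is equivariant. Let $\sigma$ be the image of $\sigma_0$ under this map. By $(*)$, both $s_T|_K$ and $s_{T'}|_K$ are the image of $\sigma$ under
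\[
C(\overline S_{\phi^\ell})\to C(S_F)\to\E|_{BK}.
\]
They are thus equal, and $s_T$ extends to a homological section $s_\G$ over $X$.

Let $j=2$ or $\ell$, and let $\Delta$ be the $j$-fold fibrewise diagonal, regarded as a map of local systems over the product of the base with $B\Sigma_j$. For any homological section $\sigma$ of $\overline T_{\phi^\ell}$ over $BN$,
\[
\Delta s=\Delta\rho_*\sigma=\rho_*^{\otimes j}\Delta\sigma=s^{\otimes j}\epsilon^{\otimes j}\Delta\sigma=s^{\otimes j}.
\]
The injectivity in Lemma~\ref{transfer} holds, with the same proof, for $\E^{\otimes j}$ over $B\G\times B\Sigma_j$. So $\Delta s_\G=s_\G^{\otimes j}$. The equivalence \eqref{phi} defined by $s_\G$ therefore satisfies $\Delta\Phi=\Phi^{\otimes j}\Delta$ equivariantly. Cup products are defined by the diagonal for $j=2$, and Steenrod operations by the equivariant diagonal for $j=\ell$. So $\Phi$ induces the required isomorphism.
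\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{sec6}

In this section $q\equiv1\bmod\ell$, and $T_c$ is the maximal torus of the compact group $G$. We use the localization theorem for elementary abelian $\ell$-groups \cite{AP}.

\begin{lemma}\label{descent}
Let $D\subset N$ be an $\ell$-subgroup with $D\cap T=1$. Suppose that $W$ acts faithfully on $T[\ell]$ and that no root is trivial on $V=T[\ell]^D$. If a fundamental class exists, then for $j\in\Z\cap(q-1)\Z_\ell$ the $j$-th power map is zero on $\widetilde C_*(T_c)$ in the derived category of $kD$-modules.
\end{lemma}

\begin{proof}
Let $d$ and $r$ be the dimension and the rank of $G$. Put $K=TD$ and $Y=(\widehat{T_F})_{hK}$. Let $\omega\in H^d(Y)$ be the pullback of a fundamental class with integral $1$, and let $\int\omega\in H^{d-r}(BK)$ be its integral over the fibre of $Y$.

Since $F$ fixes $T[\ell]$, the map $Y\to\Loop_FX$ becomes over $BT[\ell]$ the inclusion of $T_c$ in $G$, completed at $\ell$, with the conjugation action. By hypothesis $T_c$ is the whole fixed set of $T[\ell]$ on $G$. The localization formula shows that $\int\omega$ restricts on $T[\ell]$ to the Euler class $\pm\prod_{\alpha>0}\alpha$ of the normal bundle. Its restriction to $V$ is non-zero.

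The group $V$ is central in $K$ and acts trivially on $T_F$. So the pullback of $Y$ along the multiplication $V\times K\to K$ is $BV\times Y$. Write the pullback of $\omega$ as $\sum v_i\otimes\omega_i$ with $v_i\in H^*(BV)$. The component of $\sum v_i\otimes\int\omega_i$ in $H^{d-r}(BV)\otimes H^0(BK)$ is non-zero. Hence some $\omega_i\in H^r(Y)$ has non-zero integral, and $T_F$ has a homological section over $BK$. Now apply Lemma~\ref{factor} to the trivial torsor and restrict to $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp} (1)]
By Lemma~\ref{section} it suffices to rule out a fundamental class. Suppose that one exists for the group $G$ chosen below. Note that $m\in(q-1)\Z_\ell$. Let $\zeta$ be a primitive $\ell$-th root of unity.

\emph{The case $e=1$.} Let $r=2\ell+1$, and let $G$ be the quotient of $U(\ell)^r$ by the group of scalars $(z_1,\dots,z_r)$ with $\prod z_i=1$. Its centre is a circle. Let
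\[
D=\{(d_i)\in(\Z/\ell)^r\mid\textstyle\sum d_i=0\}
\]
act by cyclic permutation matrices, and let $\tau\in T$ have all its components equal to $\operatorname{diag}(1,\zeta,\dots,\zeta^{\ell-1})$. Then $\tau$ is regular and fixed by $D$, and $T_c^D=Z(G)\times\langle\tau\rangle$ consists of $\ell$ circles. Each factor $U(\ell)$ embeds in $G$, so $W$ is faithful on $T[\ell]$.

By Lemma~\ref{descent}, the $\ell$-th power map on $\widetilde C_*(T_c;\Z)$ is of the form $\ell\psi$ in the derived category of $\Z D$-modules. The map $\psi$ acts on $H_j(T_c;\Z)$ by $\ell^{j-1}$. Modulo $\ell$ it is the identity on $H_1$ and zero on the higher groups. So no differential leaves the row $H_1$ of the hypercohomology spectral sequence, and
\[
H^{*-1}(D;\widetilde C_*(T_c))\longrightarrow H^*(D;H_1(T_c))
\]
is surjective. We compare ranks over the polynomial part of $H^*(D)$, normalized so that $H^*(D)$ has rank one. By localization the source has rank $\dim\widetilde H_*(T_c^D)=2\ell-1$. The module $H_1(T_c)$ is the quotient of a sum of modules induced from proper subgroups by a trivial submodule of dimension $r-1$. So the target has rank $2\ell$, which is a contradiction.

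\emph{The case $e\ge\ell$.} Put $n=\ell e$ and
\[
G'=\{(g_1,g_2)\in U(n)^2\mid\det g_1=\det g_2\},\qquad G=G'/(\mu_\ell\times\mu_\ell).
\]
Then $Z(G)\cong S^1\times\mu_e$. Index the coordinates of the two factors by elementary abelian groups $E_1$, $E_2$ of order $n$, and let $D=E_1\times E_2$ act by translations. The characters of the $E_i$, viewed as diagonal matrices, have determinant $1$. They give elements of $T[\ell]^D$ on which no root vanishes identically. The group $W$ permutes faithfully the images of the pairs of diagonal matrices having one entry $\zeta$ and all other entries $1$. So Lemma~\ref{descent} applies with $j=e$.

The $\ell$-th power map of the maximal torus $T'_c$ of $G'$ factors through $T_c$. Hence the $n$-th power map is zero on $\widetilde C_*(T'_c)$. The lattice of $T'_c$ is
\[
L'=\{(x,y)\in\Z[E_1]\oplus\Z[E_2]\mid\textstyle\sum x_i=\sum y_i\}.
\]
Let $u$ be the sum of the basis of $\Z[E_1]$. For $v\in\Omega=E_1\sqcup E_2$ put
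\[
\gamma_v=(u-n[v],0)\quad(v\in E_1),\qquad\gamma_v=(u,n[v])\quad(v\in E_2).
\]
These loops define an equivariant map $\gamma:\bigvee_\Omega S^1\to T'_c$. The $\gamma_v$ are congruent modulo $nL'$, so the paths $t\mapsto t\gamma_v/n$ have a common end point. Thus the composite of $\gamma$ with the quotient map from the unreduced suspension of $\Omega$ factors through the $n$-th power map. It follows that $\gamma_*:k[\Omega][1]\to\widetilde C_*(T'_c)$ factors through the sum map $k[\Omega][1]\to k[1]$. We obtain an $H^*(D)$-linear map
\[
\theta:H_D^*(T'_c)\to H^{*-1}(D)
\]
which becomes integration over $\gamma_v$ on restriction to the stabilizer of $v$.

Let $\nu_i\in H^n_D(T'_c)$ be the pullback of the Thom class of the identity element of $(S^1)^{E_i}$. On the diagonal circle of $(S^1)^{E_i}$ this class restricts to $\chi_i\,dz_i$. Here $dz_i$ generates $H^1(S^1)$, and $\chi_i\in H^{n-1}(E_i)$ is the Euler class of the reduced regular representation, which is not a zero divisor. The fixed set of $D$ on $T'_c$ is $\{z_1^n=z_2^n\}$, a union of circles on which $dz_1=dz_2$. So $\chi_2\nu_1-\chi_1\nu_2$ vanishes on the fixed set, and localization gives
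\[
\chi_2\,\theta(\nu_1)=\chi_1\,\theta(\nu_2).
\]
Taking $v\in E_2$ shows that $\theta(\nu_1)|_{E_1}=\pm\chi_1$. Taking $v\in E_1$ shows that $\theta(\nu_2)|_{E_2}=0$. The component of the displayed equation in $H^{n-1}(E_1)\otimes H^{n-1}(E_2)$ now reads $\chi_1\chi_2=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp} (2)]
Put $n=\ell e$, so that $\G=SL_n/\mu_\ell$ has centre $Z\cong\mu_e$. Let $\xi$ be a root of unity of order $2(n+1)$ if $\ell$ is odd, and of order $n+1$ if $\ell=2$. We compute the residue at $\xi$ of the Poincar\'e series $P_H(t)$ of $H^*(BH)$, for finite subgroups $H\subset\G$.

Let $H_0=\F_{n^2}\rtimes\mu_{n+1}$, where $\mu_{n+1}$ acts by multiplication. This action is irreducible over $k$. By Molien's formula $P_{H_0}$ has a simple pole at $\xi$, since the only terms which contribute come from one Galois orbit of generators of $\mu_{n+1}$, and these terms are equal. Put $\kappa=|H_0|\Res_\xi P_{H_0}\ne0$.

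Suppose that $V\subset\G$ is elementary abelian of order $n^2$, and that $w\in\G$ normalizes $V$ and acts on it as a generator of $\mu_{n+1}$. The commutator form on $V$ with values in $\mu_\ell$ is zero or non-degenerate. If it were zero, the standard representation of the preimage of $V$ would be a sum of $n$ characters from a single coset of the dual of $V$. On this coset $w$ has one fixed point, and all its other orbits have length $n+1$. So $V$ would be central, which is absurd.

Hence the preimage of $V$ is a Heisenberg group acting irreducibly. The image $\overline V\subset PGL_n$ is then its own centralizer, with normalizer $\overline V.Sp(V)$. Conversely, $\mu_{n+1}\subset Sp(V)$, so lifting $\overline V\rtimes\mu_{n+1}$ gives a copy of $H_0$ in $\G$.

Let $a(H)$ be the number of subgroups of $H$ isomorphic to $H_0$. We claim that $P_H$ has at most a simple pole at $\xi$, and that
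\begin{equation}\label{res}
|H|\Res_\xi P_H=\kappa\,a(H)\,|H\cap Z|\,P_{H\cap Z}(\xi).
\end{equation}
Let $\mathcal C$ be the set of subgroups of $H$ which are cyclic modulo a normal $\ell$-subgroup. Webb's formula \cite{We} states that
\[
|H|P_H=\sum_{K\in\mathcal C}f(K)|K|P_K,\qquad\text{where }\sum_{J\subset K\in\mathcal C}f(K)=1\text{ for all }J\in\mathcal C.
\]
By M\"obius inversion on the subgroups of $Z$, the right side of \eqref{res} is a sum, over the subgroups $Z'\times H_0'\subset H$ with $Z'\subset Z$ and $H_0'\cong H_0$, of terms depending only on $Z'$. These subgroups lie in $\mathcal C$, so the right side obeys Webb's formula too. We may therefore assume that $H=P\rtimes C$, with $P$ an $\ell$-group and $C$ cyclic of order prime to $\ell$.

Suppose that $P_H$ has a pole at $\xi$. Filter $H^*(BH)$ by shifted quotients by homogeneous primes, and use induction on their dimension. This yields a quotient of positive dimension which is concentrated in the degrees $j$ with $\xi^j=1$. So the cohomology variety has a non-zero point fixed by the scalars of order $n+1$. By Quillen's stratification theorem \cite{Q1}, some $\ell'$-element $w\in H$ normalizes an elementary abelian subgroup and has an eigenvalue of order $n+1$ on it. That subgroup contains a $V$ as above. As $C_\G(V)$ is an $\ell$-group, $w^{n+1}=1$, and $V\langle w\rangle\cong H_0$. This proves the claim when $a(H)=0$.

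Now let $V\langle w\rangle\cong H_0$ lie in $H$, with $w\in C$. An $\ell$-subgroup of $Sp(V)$ normalized by $w$ is trivial, because $w$ is irreducible. So $\overline V$ is its own normalizer in the image of $P$, and hence equals that image. Thus $P=(H\cap Z)\times V$ and $V=[P,w]$. The centralizer of $w$ in $Sp(V)$ is $\langle w\rangle$, so $C=\langle w\rangle$. Therefore $H\cong(H\cap Z)\times H_0$ and $a(H)=1$, and \eqref{res} follows from the K\"unneth formula.

Finally take $H=G(\F_q)$. The orbits of $\G$ on the set of embeddings $H_0\to\G$ have finite stabilizers. By Lang's theorem, each $F$-stable orbit contains exactly $|H|$ fixed points of $F$. Let $o(q)$ be the number of these orbits. The group $H\cap Z$ is cyclic of order $\gcd(e,q-1)>1$, so \eqref{res} gives
\[
\Res_\xi P_{G(\F_q)}=\frac{\kappa}{(1-\xi)\,|\mathrm{Aut}\,H_0|}\;o(q)\gcd(e,q-1).
\]
Choose a power $q'$ of $q$ with $q'\equiv1\bmod\ell m$ and $o(q')>0$. Then $o(q)\le o(q')$ and $\gcd(e,q-1)<e=\gcd(e,q'-1)$. So $G(\F_q)$ and $G(\F_{q'})$ have different Poincar\'e series. By Theorem~\ref{main}, the second series is that of $\Loop BG$.
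\end{proof}

\end{document}
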